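\documentclass{elsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand\ef{{\mathcal F}}
\newcommand\oh{{\mathcal O}}
\newcommand\emm{{\mathfrak m}}
\newcommand\reals{{\mathbb R}}
\newcommand\Proj{\mathrm{Proj}}
\newcommand\homo{\mathrm{Hom}}
\newcommand\End{\mathrm{End}}
\newcommand\im{\mathrm{im}\,}
\newcommand\ap{\rightsquigarrow}
\newcommand\tle{\trianglelefteq}

\begin{document}
\begin{frontmatter}

\title{Comparison of Projective Modules and the Separativity Problem for Regular Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every commutative monoid $M$ with an order-unit, we construct a von Neumann regular ring $R$ and a homomorphism $M\rightarrow\Proj(R)$ that preserves and reflects the algebraic preorder. In particular, regular rings need not be separative. This settles the Separativity Problem for regular rings.

We then obtain a simple regular ring that is directly finite while its $2\times 2$ matrix ring is not, a simple stably finite regular ring that is not unit-regular, and regular rings of every finite stable rank. The first example answers Problems 1 and 3 of Goodearl's book in the negative.
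\end{abstract}

\end{frontmatter}

\section{Introduction}

How much of the Murray--von Neumann comparison theory is a consequence of algebra alone? Va\v s \cite{Vas} showed that a great deal of it survives for a class of finite Baer *-rings. Over such a ring, a dimension function classifies the finitely generated projective modules, and the monoid $\Proj(R)$ of their isomorphism classes is unchanged on passing to the regular ring of $R$. These results depend on the completeness of the projection lattice. Goodearl's realization problem (see \cite{Ara}) asks what $\Proj(R)$ can be when only regularity is kept.

The main candidate for a surviving cancellation law has been {\em separativity}:
\[P\oplus P\cong P\oplus Q\cong Q\oplus Q\;\;\Longrightarrow\;\;P\cong Q.\]
Ara, Goodearl, O'Meara and Pardo \cite{AGOP} asked whether it holds over every regular ring. They showed that it would settle several older questions. Matrix rings over directly finite regular rings would be directly finite (Problem 1 in \cite{Goodearl}), directly finite simple regular rings would be unit-regular (Problem 3 in \cite{Goodearl}), and the stable rank of a regular ring would be $1$, $2$ or $\infty$. We show that all four statements are false.

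Every conical monoid with an order-unit is realized by a hereditary ring \cite{Bergman,BD}, and every countable conical monoid order-embeds in a refinement monoid \cite{Wehrung}. For regular rings, some failures of cancellation are known \cite{CL,Moncasi}, but the general realization theorems \cite{ABP,ABCPV} concern separative monoids, and the Separativity Problem is recorded as open in \cite{ABCPV}. Our rings are versions of the free regular rings of \cite{GMM}. Free regular rings were singled out as test cases in \cite{AGNPP}. What has been missing is a way to prove that a given module is {\em not} a direct summand of another over such a ring.

In Section \ref{SectionUniversal}, we attach a universal regular category to a monoid presentation, and we describe its morphisms by finite-dimensional representations of quivers.

In Section \ref{SectionApprox}, we introduce approximate embeddings of quiver representations. They resemble degenerations of modules (see \cite{Riedtmann}), but their coefficients lie in a division ring with a non-invariant valuation ring, of the kind studied in \cite{BT,Mathiak}. This choice lets us cancel direct summands simultaneously along a one-parameter family (Lemma \ref{Cancel}).

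Section \ref{SectionMain} contains the main result: freely adjoining inner inverses creates no new inequalities among the original objects (Theorem \ref{Main}). A split monomorphism $x\rightarrow y$ gives a family of approximate embeddings that moves $x$ into $y$. We remove the inner inverses from this family one at a time. A dimension count along the parameter interval then gives $x\leq y$ in the monoid.

In Section \ref{SectionCorollaries}, we deduce the failure of separativity (Corollary \ref{NonSeparative}), construct the simple examples (Theorem \ref{Simple}) and realize the finite stable ranks (Theorem \ref{StableRank}).

\section{Universal Regular Rings}
\label{SectionUniversal}

\subsection{Basics.}

Fix a field $k$. Rings are unital and monoids are commutative. In a monoid, $x\leq y$ means that $x+z=y$ for some $z$. An element $u$ is an {\em order-unit} if every element is below a multiple of $u$. A ring or a category is {\em regular} if every $\varphi$ has an {\em inner inverse}, that is, some $\psi$ with $\varphi\psi\varphi=\varphi$. A ring $R$ is {\em directly finite} if $ab=1$ implies $ba=1$, and {\em stably finite} if all the rings $M_n(R)$ are directly finite.

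Let $M=\langle\Sigma\;|\;a_j=b_j\rangle$ be a monoid presentation. We call the elements of $\Sigma$ {\em sorts}, and finite sequences of sorts {\em lists}. A list also denotes its vector of multiplicities in ${\mathbb Z}^{(\Sigma)}$ and its class in $M$. We use $k$-linear categories whose objects are the lists and whose direct sum is concatenation, so that morphisms are matrices. We write $x\lesssim y$ if $x$ is a retract of $y$.

\begin{defn}
The category $\ef$ of the presentation is given by the following generators and relations. Start with mutually inverse morphisms $\theta_j:a_j\rightarrow b_j$ and $\theta_j^{-1}$. For each matrix $\varphi$ of formal expressions in the generators already present, adjoin a generator $\varphi^-$ with the relation $\varphi\varphi^-\varphi=\varphi$. Repeat this step countably many times.
\end{defn}

The category $\ef$ is regular, and lists that are equal in $M$ are isomorphic in $\ef$.

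\subsection{Diagrams and Structures.}

Suppose that we are given finitely many sorts $i$ and finitely many {\em symbols} $j$. Each symbol has a list $g_j$, called its {\em type}. Form a quiver whose vertices are the sorts and the symbols, with one arrow $i\rightarrow j$ for each occurrence of $i$ in $g_j$. A {\em diagram} is a finite-dimensional representation of this quiver over $k$. We regard a list as the diagram that has one copy of $k$ at $i$ for each occurrence of $i$ and is zero at all symbols.

Let $C$ be a diagram with $C_j=0$. A morphism $\iota:C\rightarrow g_j$ amounts to one linear functional for each arrow into $j$. We write $C[\iota]$ for the diagram obtained from $C$ by placing $k$ at $j$ and these functionals on the arrows.

A {\em structure} $V$ consists of vector spaces $V_i$ and subspaces $\Lambda_j\subseteq g_j(V)$. Here $g(V)$ is the direct sum of the $V_i$ along the list $g$. A diagram $B$ gives a structure $B^*$, with spaces $B_i^*$ and with $\Lambda_j$ the image of $B_j^*$ under the transposed arrows. Put
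\[B(V)=\homo(B^*,V)=\ker\Big(\bigoplus_i B_i\otimes V_i\longrightarrow\bigoplus_j B_j\otimes(g_j(V)/\Lambda_j)\Big).\]
This agrees with the notation for lists. The functor $B\mapsto B(V)$ is left exact, so it preserves kernels and pullbacks. Note that $C[\iota](V)=\{\gamma\in C(V)\;|\;\iota\gamma\in\Lambda_j\}$.

\subsection{Theories.}

An {\em axiom} is a morphism of diagrams $E\rightarrow G$. A structure $V$ {\em satisfies} it if $E(V)\rightarrow G(V)$ is onto. A {\em theory} is a finite sequence of symbols, each carrying axioms of one of the two kinds below. Its {\em models} are the structures satisfying all the axioms. In both kinds, the diagrams $C$ and $C'$ involve only earlier symbols, and the morphisms $\iota:C\rightarrow g$ and $\iota':C'\rightarrow g'$ must be injective on all models of the earlier axioms.

\begin{itemize}
\item[(S1)] An {\em isomorphism symbol} has type $g\oplus g'$. With $E=(C\oplus C')[\iota\oplus\iota']$, its axioms are
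\[E\rightarrow C,\qquad E\rightarrow C',\qquad 0\rightarrow C[(\iota,0)],\qquad 0\rightarrow C'[(0,\iota')].\]
They say that $E(V)$ is the graph of an isomorphism $C(V)\rightarrow C'(V)$. The symbol is {\em basic} if $\iota$ and $\iota'$ are the identity maps of the two sides of a defining relation of $M$.

\item[(S2)] A {\em complement symbol} has type $g$. Its axioms are
\[(g\oplus C)[(1,\iota)]\rightarrow g,\qquad 0\rightarrow C[\iota].\]
They say that $g(V)=\iota C(V)\oplus\Lambda$.
\end{itemize}

All the nonzero maps displayed are projections. We call the targets of the axioms with source $0$ {\em slots}. The kernel of each of the other axioms is a slot. Hence every axiom is bijective on every model.

Suppose that a linear map $\varphi:x(V)\rightarrow y(V)$ is given for every model $V$. We call it {\em definable} if there are morphisms of diagrams $p:B\rightarrow x$ and $p':B\rightarrow y$ such that, on every model, $p$ is bijective and $\varphi=p'p^{-1}$. By taking pullbacks, we see that composites, linear combinations and matrices of definable maps are definable.

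\begin{prop}\label{Encoding}
If $x\lesssim y$ in $\ef$, then some theory, consisting of basic symbols followed by complement symbols, has a definable map $x(V)\rightarrow y(V)$ that is injective on all models.
\end{prop}
\begin{pf}
An equation $\psi\varphi=1_x$ follows from finitely many defining relations. So it suffices to interpret finitely many generators of $\ef$ by definable maps satisfying their relations. We do this in the order in which they were adjoined. A basic symbol interprets $\theta_j$ and $\theta_j^{-1}$.

Suppose that $\varphi:g(V)\rightarrow g'(V)$ is defined by $(B,p,p')$. Adjoin a complement symbol for $p:\ker p'\rightarrow g$. Then $g(V)=\ker\varphi\oplus\Lambda$, and $p$ identifies $B[p](V)$ with $\Lambda$. So $p':B[p]\rightarrow g'$ is injective on models, with image $\im\varphi$. Adjoin a complement symbol for this morphism too. Its first axiom defines a projection $g'(V)\rightarrow B[p](V)$. The composite of this projection with $p$ is a definable inner inverse of $\varphi$. \qed
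\end{pf}

\section{Approximate Embeddings}
\label{SectionApprox}

In this section, vectors are rows, matrices act on the right, and subspaces are left subspaces.

\subsection{A Division Ring.}

Let $F=k(\rho_1,\rho_2,\ldots)$ and $K=F(t,c)$ be rational function fields. Let $\sigma$ be the $F$-endomorphism of $K$ with $\sigma(t)=t^2$ and $\sigma(c)=c^2$. For $\delta\in\reals$, let $v_\delta$ be the valuation of $K$ that sends a polynomial to the least value of $m+n\delta$ over its monomials $t^mc^n$. Then $v_\delta\sigma=2v_\delta$.

The skew polynomials $f=\sum s^na_n$, with $a_n\in K$ and $as=s\sigma(a)$, form a right Ore domain. Let $D$ be its division ring of fractions. The field $F$ is central in $D$. For fixed $\delta$ and $f\neq0$, put
\[\widehat f(r)=\min_n\,(2^nr+v_\delta(a_n)),\qquad r\in\reals.\]
This is an increasing homeomorphism of $\reals$. Put $\widehat 0=\infty$. We have
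\begin{equation}\label{Hat}
\widehat{fg}=\widehat g\circ\widehat f,\qquad\widehat{f+g}\geq\min(\widehat f,\widehat g).
\end{equation}
To see the first formula, let $g=\sum s^mb_m$. The term $s^{n+m}\sigma^m(a_n)b_m$ of $fg$ has the value $2^m(2^nr+v_\delta(a_n))+v_\delta(b_m)$ at $r$. Among the terms of least value there is exactly one of least degree, so it cannot be cancelled.

Thus $f\mapsto\widehat f$ extends to $D$, and common right denominators show that (\ref{Hat}) still holds. For $f\neq0$, the number $\widehat f(r)$ depends continuously on $(\delta,r)$. For a matrix $A$, let $\widehat A$ be the minimum of the functions of its entries. Then $\widehat{AB}\geq\widehat B\circ\widehat A$, and $\widehat A$ is an increasing homeomorphism of $\reals$ unless $A=0$.

Write $v(A)=\widehat A(0)$, leaving $\delta$ understood. By (\ref{Hat}), $\oh=\{f\;|\;v(f)\geq0\}$ is a local ring with maximal ideal $\emm=\{f\;|\;v(f)>0\}$. It contains $f$ or $f^{-1}$ for every $f\neq0$. Put $\overline D=\oh/\emm$. For a subspace $Y\subseteq D^n$, let $\overline Y$ be the image of $Y\cap\oh^n$ in $\overline D^n$.

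Every subspace $Y$ has a {\em pivot basis}, meaning a basis whose matrix lies over $\oh$ and contains an identity submatrix of full size. Indeed, a nonzero vector of $Y$, divided on the left by a suitable one of its entries, lies in $\oh^n$ and has an entry $1$. Apply induction to the vectors of $Y$ that vanish in this position, and then clear the new pivot positions in the first vector. A pivot basis reduces to a basis of $\overline Y$, so $\dim\overline Y=\dim Y$.

\begin{lem}\label{Semicontinuity}
For a subspace $Y\subseteq D^l\oplus D^m$, the dimension of $\overline Y\cap(0\oplus\overline D^m)$ is a lower semicontinuous function of $\delta$.
\end{lem}
\begin{pf}
At $\delta_0$, lift a basis of the intersection to a matrix $(A',A)$ with rows in $Y\cap\oh^{l+m}$. Then $v(A')>0$. After left multiplication by an invertible matrix over $\oh$, we may assume that $A$ contains an identity submatrix of full size. For $\delta$ near $\delta_0$, we still have $v(A')>0$. If $v(\xi A)\geq0$ at such a $\delta$, then $v(\xi)\geq0$, and so $v(\xi A')>0$. Hence the row space of $(A',A)$ reduces into $0\oplus\overline D^m$. \qed
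\end{pf}

Let $\Gamma$ be a matrix with independent rows. We call a matrix $A$ {\em $\Gamma$-negligible at $\delta$} if $v(\xi\Gamma)\geq0$ implies $v(\xi A)>0$ for all vectors $\xi$.

\begin{lem}\label{Uniform}
If $A$ is $\Gamma$-negligible at each point of a compact set $I$, then there is $\varepsilon>0$ such that, for all $\delta\in I$, all $r\in\reals$ and all $\xi$,
\[\widehat{\xi\Gamma}(r)\geq-\varepsilon\;\;\Longrightarrow\;\;\widehat{\xi A}(r)\geq\varepsilon.\]
\end{lem}
\begin{pf}
At $\delta_0\in I$, choose an invertible $T$ such that $T\Gamma$ is a pivot basis, and a $0$--$1$ matrix $\Pi$ with $T\Gamma\Pi=1$. Then $A=\Gamma H$ for $H=\Pi TA$, and $v(H)>0$. By continuity, $\widehat H(-\varepsilon)\geq\varepsilon$ for some $\varepsilon>0$ and all $\delta$ near $\delta_0$. Now use compactness. \qed
\end{pf}

\subsection{Cancellation.}

Let $I$ be a compact interval, possibly a point. We take $I=[-2,2]$ unless we say otherwise.

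\begin{defn}
An {\em approximate embedding} $\Gamma:B\ap B'$ of diagrams consists of $D$-linear maps $\Gamma_\nu:D\otimes B_\nu\rightarrow D\otimes B'_\nu$, one for each vertex $\nu$, such that
\begin{itemize}
\item[(E1)] $\Gamma_i$ is injective for every sort $i$;
\item[(E2)] for every arrow $a:i\rightarrow j$, the {\em error} $\Gamma_ia-a\Gamma_j$ is $\Gamma_i$-negligible at every $\delta\in I$.
\end{itemize}
We write $B\preceq B'$ if such a $\Gamma$ exists. A specified direct summand of $B'$ is {\em idle at $\delta$} if, for every sort $i$, the corresponding block of $\Gamma_i$ is $\Gamma_i$-negligible at $\delta$.
\end{defn}

The matrices $\Gamma_\nu$ do not depend on $\delta$; only the valuation does. Direct sums of approximate embeddings, and their restrictions to direct summands of the source, are approximate embeddings. These operations preserve idleness. A diagram that vanishes at all sorts is $\preceq0$.

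We shall keep track of at most two idleness conditions at a time. A {\em margin} for $\Gamma$ is an $\varepsilon$ that satisfies Lemma \ref{Uniform} for all the errors on $I$, and for the idle blocks at their points $\delta$.

\begin{lem}\label{Split}
If $p:B\rightarrow B'$ is a morphism of diagrams, then $B\preceq B'\oplus\ker p$.
\end{lem}
\begin{pf}
At each vertex choose a $k$-linear retraction $\pi$ onto $\ker p$, and put $\Gamma=(p,\pi t)$. The map $\pi a-a\pi$ vanishes on $\ker p$, so it equals $pH$ for a matrix $H$ over $k$. The error is therefore $(0,pHt)$, which is negligible. For later use, note that $v(\xi\Gamma_i)\geq0$ implies $v(\xi)\geq-1$. \qed
\end{pf}

The next lemma is the reason for working over $D$. We feed the output in $Z$ back into the input after multiplying it by a power of $s$. This power is a unit of $\oh$, yet it makes small errors much smaller.

\begin{lem}\label{Cancel}
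An approximate embedding $\Gamma:B\oplus Z\ap B'\oplus Z$ gives an approximate embedding $\Delta:B\ap B'$. The given idleness conditions on summands of $B'$ are preserved.
\end{lem}
\begin{pf}
Let $\varepsilon$ be a margin. For each sort $i$, choose a right inverse $H_i$ of $\Gamma_i$. By compactness there is $L>0$ such that, for all $\delta\in I$, all vertices $\nu$ and all sorts $i$,
\[\widehat{\Gamma_\nu}(L)\geq\varepsilon,\qquad\widehat{H_i}(-\varepsilon)\geq-L.\]
Choose $m$ with $2^m\varepsilon>L$ and put $w=s^m$. Then $\widehat{\zeta w}=2^m\widehat\zeta$ for every vector $\zeta$.

Let $N$ be the block of $\Gamma_\nu$ from $Z_\nu$ to $Z_\nu$. We claim that
\begin{equation}\label{Loop}
d=(dN+e)w\;\mbox{ and }\;v(e)\geq\varepsilon\;\;\Longrightarrow\;\;v(d)\geq L.
\end{equation}
Otherwise $\widehat d(r)=L$ for some $r>0$. Evaluating the equation at $r$ gives $L\geq2^m\varepsilon$, a contradiction. If $e=0$, the same argument works for $r$ of either sign, and it shows that $d=0$. Hence $1-Nw$ is invertible. So for each $\xi$ there is a unique solution of
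\[(\xi,\zeta'w)\Gamma_\nu=(\eta,\zeta').\]
Define $\xi\Delta_\nu=\eta$.

Let $\nu=i$ be a sort. We claim that $v(\eta)\geq0$ implies $v(\zeta')\geq-\varepsilon$, and that $\eta=0$ implies $\zeta'=0$. If either assertion fails, there is $r$ with $\widehat{\zeta'}(r)=-\varepsilon$ and $\widehat\eta(r)\geq0$. Since $(\xi,\zeta'w)=(\eta,\zeta')H_i$, we get $-2^m\varepsilon\geq-L$, again a contradiction. The second assertion proves (E1). The first, together with the choice of $\varepsilon$, proves that idleness is preserved.

For (E2), let $a:i\rightarrow j$ be an arrow and let $v(\eta)\geq0$. Since $v(\eta,\zeta')\geq-\varepsilon$, we have
\[(\eta a,\zeta'a)=(\xi a,\zeta'aw)\Gamma_j+(e_1,e_2),\qquad v(e_1,e_2)\geq\varepsilon.\]
Subtract the equation $(\xi a\Delta_j,\omega)=(\xi a,\omega w)\Gamma_j$ that defines $\xi a\Delta_j$, and put $d=(\zeta'a-\omega)w$. The result is
\[(\eta a-\xi a\Delta_j,\;dw^{-1})=(0,d)\Gamma_j+(e_1,e_2).\]
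Its second component and (\ref{Loop}) give $v(d)\geq L$. Its first component then gives $v(\eta a-\xi a\Delta_j)\geq\varepsilon$. \qed
\end{pf}

In particular, $\preceq$ is transitive: add two approximate embeddings and cancel the middle term.

\subsection{Compression.}

An approximate embedding may have many slots in its target. We show that the number actually needed is governed by a rank at the symbol.

Let $n$ be a symbol, let $\iota:C\rightarrow g_n$ be a morphism with $C_n=0$, and put $N=\ker\iota$. Consider an approximate embedding
\[\Gamma:B\ap B'\oplus C[\iota]^m.\]
Let $\mathcal A$ be the set of arrows into $n$ that are nonzero on $C[\iota]$, and assume that they vanish on $B'$. Let $Y\subseteq(D\otimes B'_n)\oplus D^m$ be the image of $\Gamma_n$. We call $\dim(\overline Y\cap(0\oplus\overline D^m))$ the {\em load} of $C[\iota]^m$ at $\delta$. It is lower semicontinuous by Lemma \ref{Semicontinuity}.

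\begin{lem}\label{Compress}
Suppose that the load is at most $\alpha$ throughout $I$. Let $B^\flat$ be $B$ with the arrows in $\mathcal A$ replaced by zero, and let $U$ be the diagram with $k^m$ at $n$ and zero elsewhere. Then there is an approximate embedding
\[\Delta:B^\flat\ap B'\oplus C^\alpha\oplus N^m\oplus U\]
with $\Delta_n=\Gamma_n$. The given idleness conditions on summands of $B'$ are preserved.
\end{lem}
\begin{pf}
The entries of $\Gamma$ lie in the division subring $D_0$ built from finitely many of $\rho_1,\rho_2,\ldots$. Let $\rho$ be an $m\times\alpha$ matrix of distinct unused indeterminates. We first show that for each $\delta\in I$ there is a matrix $H$ over $\oh$ such that
\begin{equation}\label{Generic}
\lambda(1\oplus\rho)H=\lambda\qquad\mbox{for all }\lambda\in Y.
\end{equation}
If $d_\mu\in D_0$ and $\rho^\mu$ are distinct monomials, then $v(\sum d_\mu\rho^\mu)=\min v(d_\mu)$. This follows from the definition of $\widehat f$ after taking a common right denominator. So $\overline D$ contains the polynomial ring $\overline{D_0}[\rho]$ in central indeterminates.

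Let $T$ be a pivot basis of $Y$ with entries in $D_0$. By the bound on the load, there is a $0$--$1$ matrix $\rho^0$ such that $\overline T(1\oplus\rho^0)$ has independent rows. Comparing terms of lowest degree in $\rho-\rho^0$, we see that $\overline T(1\oplus\rho)$ has independent rows over $\overline{D_0}[\rho]$. The rows remain independent over the Ore quotient ring, and hence over $\overline D$. Thus $T(1\oplus\rho)$ has a right inverse $H'$ over $\oh$, and $H=H'T$ satisfies (\ref{Generic}).

Let $\varepsilon$ be a margin for $\Gamma$. Choose $l$ with $2^{-l}<\varepsilon$ and put $\tau=s^lts^{-l}$. Then $\widehat\tau(r)=r+2^{-l}$. At each vertex choose a $k$-linear retraction $\pi:C^m\rightarrow N^m$. For $\nu\neq n$, write $\xi\Gamma_\nu=(\eta,\zeta)$ with $\zeta\in D^m\otimes C_\nu$, and define
\[\xi\Delta_\nu=(\eta,\;\zeta\rho,\;\zeta\pi\tau).\]

Let $\nu=i$ be a sort, and write $\zeta\iota$ for the family of vectors $\zeta a\in D^m$ with $a\in\mathcal A$. We claim that, for every $r$,
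\begin{equation}\label{Visible}
\widehat{\xi\Gamma_i}(r)\geq-\varepsilon\;\mbox{ and }\;\widehat{\xi\Delta_i}(r)\geq0\;\;\Longrightarrow\;\;\widehat{\zeta\iota}(r)\geq0.
\end{equation}
Indeed, for $a\in\mathcal A$ we have $(0,\zeta a)=\lambda+e$, where $\lambda=\xi a\Gamma_n\in Y$ and $\widehat e(r)\geq\varepsilon$. So $\lambda(1\oplus\rho)=(0,\zeta\rho a)-e(1\oplus\rho)$ has a nonnegative value at $r$. By (\ref{Generic}) the same is true of $\lambda$, and hence of $\zeta a$.

The hypotheses of (\ref{Visible}) cannot hold with $\widehat{\xi\Gamma_i}(r)=-\varepsilon$. For $\zeta$ is obtained from $(\zeta\iota,\zeta\pi)$ by a matrix over $k$, and $\eta$, $\zeta\iota$ and $\zeta\pi$ would all have values at least $-2^{-l}>-\varepsilon$ at $r$. Since $\widehat{\xi\Gamma_i}$ is an increasing homeomorphism for $\xi\neq0$, it follows that $\Delta_i$ is injective and that
\[v(\xi\Delta_i)\geq0\;\;\Longrightarrow\;\;v(\xi\Gamma_i)\geq-\varepsilon\;\mbox{ and }\;v(\zeta\iota)\geq0.\]
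This preserves idleness. It also handles the arrows into $n$, whose errors are either zero or unchanged.

Finally, let $a:i\rightarrow j$ with $j\neq n$, and let $v(\xi\Delta_i)\geq0$. The error $(e_1,e_2)$ of $\Gamma$ at $\xi$ has value at least $\varepsilon$. The error of $\Delta$ at $\xi$ is
\[(e_1,\;e_2\rho,\;e_2\pi\tau+\zeta(\pi a-a\pi)\tau).\]
The map $\pi a-a\pi$ vanishes on $N_i^m$, so it factors through $\iota$. As $v(\zeta\iota)\geq0$, this error has positive value. \qed
\end{pf}

\section{Comparison in Universal Regular Rings}
\label{SectionMain}

\subsection{Consequences of the Axioms.}

Fix a theory. We write $B\tle B'$ if $B\oplus E\preceq B'\oplus G$ for some finite direct sum $E\rightarrow G$ of its axioms. The relation $\tle$ respects direct sums. By Lemma \ref{Cancel}, it is transitive and common summands can be cancelled from it.

The proof of the next lemma uses the standard construction of a free model.

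\begin{lem}\label{Chase}
If $p:C\rightarrow B$ is onto on every model, then $B\tle C$. In particular, $B\tle0$ if $B$ vanishes on every model.
\end{lem}
\begin{pf}
We build diagrams $B=B^0\leftarrow B^1\leftarrow\cdots$. At step $l$, choose an axiom $E\rightarrow G$ and a morphism $B^l\rightarrow G$, and let $B^{l+1}$ be the pullback. The spaces $\homo(B^l,G)$ are finite-dimensional. So we can arrange that, for every axiom, every morphism $B^l\rightarrow G$ lifts to $E$ on some later term.

The pullback is the kernel of a morphism $B^l\oplus E\rightarrow G$. Hence $B^l\tle B^{l+1}$ by Lemma \ref{Split}. Let $N^l$ be the kernel of the composite $q:B^l\rightarrow B$. The kernel of $N^{l+1}\rightarrow N^l$ is the kernel of an axiom, so it is zero or a slot. Every slot is $\tle0$. Lemma \ref{Split} and induction give $N^l\tle0$.

Let $V$ be the direct limit of the structures $(B^l)^*$. For any diagram $G$, each element of $G(V)$ factors through some $(B^l)^*$. By choosing linear lifts at the symbols, we see that it is the transpose of a morphism $B^l\rightarrow G$. Therefore $V$ is a model.

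The canonical element of $B(V)$ now lifts to $C(V)$. So, for large $l$, there is a morphism $f:B^l\rightarrow C$ such that $pf$ and $q$ agree at all sorts. Then $q(\ker f)$ vanishes at all sorts, and Lemma \ref{Split} gives $\ker f\preceq q(\ker f)\oplus(\ker f\cap N^l)\preceq N^l$. Thus
\[B\tle B^l\preceq C\oplus\ker f\tle C.\]
For the last assertion, take $C=0$. \qed
\end{pf}

\subsection{Transfers.}

\begin{defn}
A {\em transfer} from a list $x$ to a list $y$ is an approximate embedding over $[-2,2]$
\[x\oplus E\ap x\oplus y\oplus G,\]
where $E\rightarrow G$ is a finite direct sum of axioms, $y$ is idle at $\delta=2$, and $x$ is idle at $\delta=-2$.
\end{defn}

\begin{prop}\label{Start}
If a theory has a definable map $x(V)\rightarrow y(V)$ that is injective on all models, then it has a transfer from $x$ to $y$.
\end{prop}
\begin{pf}
Let $(B,p,p')$ define the map. Let $\Gamma$ and $\Gamma'$ be the approximate embeddings of Lemma \ref{Split} for $p$ and $p'$. Their entries commute with $c$, so
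\[(\Gamma,\Gamma'c):B\ap x\oplus\ker p\oplus y\oplus\ker p'\]
is an approximate embedding. If the image of a vector $\xi$ at a sort has nonnegative value, then $v(\xi)\geq-1$ and $v(\xi)+\delta\geq-1$. At $\delta=2$ this gives $v(\xi p'c)\geq1$, so $y$ is idle. At $\delta=-2$ it gives $v(\xi p)\geq1$, so $x$ is idle.

By Lemma \ref{Chase}, $x\tle B$ and $\ker p\oplus\ker p'\tle0$. Add approximate embeddings that witness these two relations, and cancel $B\oplus\ker p\oplus\ker p'$. \qed
\end{pf}

\begin{prop}\label{Eliminate}
Suppose that a theory has a transfer from $x$ to $y$ and that its last symbol is a complement symbol. Then the theory without this symbol also has a transfer from $x$ to $y$.
\end{prop}
\begin{pf}
Let the last symbol $n$ be attached to $\iota:C\rightarrow g$. The transfer has the form
\[x\oplus E\oplus(g\oplus C)[(1,\iota)]^\alpha\ap x\oplus y\oplus G\oplus g^\alpha\oplus C[\iota]^m,\]
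where $E\rightarrow G$ is a sum of earlier axioms. The source has dimension $\alpha$ at $n$, so the load is at most $\alpha$. Apply Lemma \ref{Compress} and delete the vertex $n$. We obtain
\[x\oplus E\oplus g^\alpha\oplus C^\alpha\ap x\oplus y\oplus G\oplus g^\alpha\oplus C^\alpha\oplus(\ker\iota)^m\]
with the same idleness conditions. The diagram $\ker\iota$ vanishes on all models of the shorter theory. So $(\ker\iota)^m\tle0$ in that theory, by Lemma \ref{Chase}. Add a witness for this relation and cancel $g^\alpha\oplus C^\alpha\oplus(\ker\iota)^m$. \qed
\end{pf}

Call the presentation of $M$ {\em homogeneous} if the sorts have positive integer degrees such that $\deg a_j=\deg b_j$ for all $j$.

\begin{prop}\label{Count}
Suppose that the presentation is homogeneous. If a theory with only basic symbols has a transfer from $x$ to $y$, then $x\leq y$ in $M$.
\end{prop}
\begin{pf}
Let $\Gamma$ be the transfer. Suppose that it uses the axioms of the symbol $j$ with targets $a_j$ and $b_j$ exactly $\alpha_j$ and $\beta_j$ times. Let $r_j$ and $r'_j$ be the loads at $\delta$ of its two groups of slots, those belonging to $a_j$ and to $b_j$. The matrix $\Gamma_j$ has $\alpha_j+\beta_j$ rows, so
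\[r_j+r'_j\leq\alpha_j+\beta_j.\]

For each vertex $\nu$, let $W_\nu$ be the reduction of the image of $\Gamma_\nu$. By (E2), every arrow $i\rightarrow j$ maps $W_i$ into $W_j$. Take a vector of $W_i$ and an occurrence of $i$ in $a_j$. The corresponding arrow reads off the coordinates of this vector at that occurrence in the slots of the first group, and it is zero on the second group. These coordinates therefore lie in a fixed space of dimension $r_j$. The same holds for $b_j$ and $r'_j$.

By (E1), $\dim W_i$ is the dimension of the source at $i$. Hence, coordinatewise in ${\mathbb Z}^{(\Sigma)}$,
\[x+\sum_j(\alpha_j+\beta_j)(a_j+b_j)\;\leq\;x+y+\sum_j\big((\alpha_j+r_j)a_j+(\beta_j+r'_j)b_j\big).\]
In other words,
\begin{equation}\label{Room}
w(\delta)=y+\sum_j\big((r_j-\beta_j)a_j+(r'_j-\alpha_j)b_j\big)\geq0.
\end{equation}
An idle summand contributes nothing to $W_i$. So $w(2)\geq y$ and $w(-2)\geq x$ coordinatewise.

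Let $J(\delta)$ be the set of integer vectors $n=(n_j)$ with $r_j-\beta_j\leq n_j\leq\alpha_j-r'_j$ for all $j$. It is nonempty. For $n\in J(\delta)$, put $y_n=y+\sum_jn_j(a_j-b_j)$. Then
\[y_n=w(\delta)+\sum_j\big((n_j-r_j+\beta_j)a_j+(\alpha_j-r'_j-n_j)b_j\big).\]
All terms on the right are nonnegative. Since $a_j=b_j$ in $M$, the class $\mu(\delta)$ of $y_n$ in $M$ does not depend on the choice of $n\in J(\delta)$.

The loads are lower semicontinuous, so $J(\delta')\subseteq J(\delta)$ for $\delta'$ near $\delta$. Thus $\mu$ is locally constant, and hence constant. At $\delta=2$ we have $y_n\geq y$ coordinatewise and $\deg y_n=\deg y$, so $y_n=y$. At $\delta=-2$ we have $y_n\geq x$. Therefore $x\leq\mu(-2)=\mu(2)=y$ in $M$. \qed
\end{pf}

\subsection{The Comparison Theorem.}

\begin{thm}\label{Main}
Let $\ef$ be the category of any presentation of a monoid $M$. For all lists $x$ and $y$, we have $x\lesssim y$ in $\ef$ if and only if $x\leq y$ in $M$.
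\end{thm}
\begin{pf}
If $x\leq y$, then clearly $x\lesssim y$. For a homogeneous presentation, the converse follows from Propositions \ref{Encoding}, \ref{Start}, \ref{Eliminate} and \ref{Count}.

In general, adjoin a sort $o$ and pad the shorter side of each relation with copies of $o$. This gives a homogeneous presentation of a monoid $M'$, with category $\ef'$. The quotient of $\ef'$ by the morphisms that factor through multiples of $o$ is regular, and $a_j\cong b_j$ in it. So $\ef$ maps to this quotient by a functor that fixes lists. If $x\lesssim y$ in $\ef$, it follows that $x\lesssim y\oplus no$ in $\ef'$ for some $n$. Then $x\leq y+no$ in $M'$. Now apply the homomorphism $M'\rightarrow M$ that sends $o$ to $0$. \qed
\end{pf}

\section{Corollaries}
\label{SectionCorollaries}

\subsection{Separativity.}

\begin{cor}\label{Embedding}
Let $M$ be a monoid with an order-unit $u$, and let $k$ be any field. There are a regular $k$-algebra $R$ and a homomorphism $\phi:M\rightarrow\Proj(R)$ such that $\phi(u)=[R]$ and
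\[\phi(x)\leq\phi(y)\;\;\mbox{ if and only if }\;\;x\leq y.\]
If $\leq$ is a partial order on $M$, then $\phi$ is an order-embedding.
\end{cor}
\begin{pf}
Choose a presentation of $M$ and represent $u$ by a list. Put $R=\End_\ef(u)$ and $\phi(x)=[\homo_\ef(u,x)]$. Every list is a retract of a multiple of $u$. So $\homo_\ef(u,-)$ is a fully faithful functor into the finitely generated projective right $R$-modules, and Theorem \ref{Main} applies. \qed
\end{pf}

\begin{cor}\label{NonSeparative}
Over every field there is a regular algebra that is not separative.
\end{cor}
\begin{pf}
Take $M=\langle u\;|\;2u=3u\rangle$. Then $R^2\cong R^3\cong R^4$, while $R^2$ is not isomorphic to a direct summand of $R$. So $P=R$ and $Q=R^2$ violate separativity. \qed
\end{pf}

\subsection{Simple Rings.}

In this subsection, $k$ is countable. For $m\geq1$, let $\ef_m$ be the category of one of the following presentations. The case is kept fixed as $m$ varies.
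\begin{itemize}
\item[(I)] One sort $e$, with the relation $(m+1)e=(m+2)e$.
\item[(II)] Two sorts $e$ and $f$, with the relations $a=(m+1)e$ for all lists $a$ of length $m+1$.
\end{itemize}
No relation applies to a list of length at most $m$. Any two longer lists are equal in the monoid in case (I). They are equal in case (II) exactly when their lengths agree.

The next proof adapts the use of convergent sequences of matrices in \cite{CL} and \cite{GMM}; see also Section 4 of \cite{Ara}.

\begin{lem}\label{Full}
Let $\varphi$ be a nonzero morphism of $\ef_m$. There are $n,N\geq1$ and a $k$-linear functor $\Phi:\ef_m\rightarrow\ef_{m(n+N)}$ such that $\Phi(i)=ne\oplus Ni$ for each sort $i$, and $1_e$ factors through $\Phi(\varphi)$.
\end{lem}
\begin{pf}
The category $\ef_m$ is countable, and its sorts are nonzero objects by Theorem \ref{Main}. So it acts faithfully on vector spaces $V_i$ of countably infinite dimension. Choose countable-dimensional subspaces of the $V_i^*$ that separate points and are stable under the transposed action. A nondegenerate pairing of countable-dimensional spaces has dual bases \cite{Mackey}. In these bases, every morphism of $\ef_m$ is a row- and column-finite matrix.

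For each $n$, put $N=mn+1$ and $\Phi_n(i)=ne\oplus Ni$ in $\ef_{m(n+N)}$. Label the first $n$ summands of $\Phi_n(i)$ by the first $n$ basis vectors of $V_i$. Say that a sequence $\psi_n:\Phi_n(x)\rightarrow\Phi_n(y)$ {\em converges} to $\psi:x\rightarrow y$ if each labelled row and column of $\psi_n$ eventually equals that of $\psi$, with zeros in the unlabelled positions. Limits respect sums and products, and every $\psi$ is the limit of its truncations.

A sequence converges to zero exactly when its rows and columns with the first $l_n$ labels vanish, for some $l_n\rightarrow\infty$. Such a sequence has inner inverses that also converge to zero. We now define functors $\Phi_n$ on the generators, in order, so that the images of each generator converge to that generator.

Suppose that $\psi_n\rightarrow\psi$ and $\psi'_n\rightarrow\psi'$, where $\psi\psi'\psi=\psi$. Choose inner inverses $\chi_n\rightarrow0$ of $\psi_n-\psi_n\psi'_n\psi_n$. Then
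\[\psi'_n+(1-\psi'_n\psi_n)\chi_n(1-\psi_n\psi'_n)\]
is an inner inverse of $\psi_n$ that converges to $\psi'$. This handles the generators $\psi^-$.

Consider a generator $\theta:a\rightarrow b$, with truncations $\psi_n$. The same formula, used over $k$, gives inner inverses $\psi'_n\rightarrow\theta^{-1}$ that are scalar matrices supported on the labelled summands. The idempotents $1-\psi'_n\psi_n$ and $1-\psi_n\psi'_n$ converge to zero. Their images are isomorphic to lists of length at least $(m+1)N>m(n+N)$, and the two lengths agree in case (II). So there are mutually inverse isomorphisms $\chi_n$ and $\chi'_n$ between these images, and both converge to zero. Then $\psi_n+\chi_n$ and $\psi'_n\psi_n\psi'_n+\chi'_n$ are mutually inverse and converge to $\theta$ and $\theta^{-1}$.

Thus $\Phi_n(\varphi)\rightarrow\varphi$. For large $n$, some entry of $\Phi_n(\varphi)$ is a nonzero scalar multiple of $1_e$. Take $\Phi=\Phi_n$. \qed
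\end{pf}

\begin{thm}\label{Simple}
Let $k$ be a countable field.
\begin{enumerate}
\item For every $m\geq1$, there is a simple regular $k$-algebra $R$ such that $M_m(R)$ is directly finite and $M_{m+1}(R)$ is not.
\item There are a simple, stably finite, regular $k$-algebra $R$ and a projective module $P\not\cong R$ such that $R\oplus R\cong R\oplus P\cong P\oplus P$. In particular, $R$ is not unit-regular.
\end{enumerate}
\end{thm}
\begin{pf}
Use case (I) for (1), and case (II) with $m=1$ for (2). Starting from $m_0=m$, we choose functors $\ef_{m_0}\rightarrow\ef_{m_1}\rightarrow\cdots$ by Lemma \ref{Full}. Let $u_l$ be the image in $\ef_{m_l}$ of the original object $e$, and put $R_l=\End(u_l)$. Note that $u_l$ is a multiple of $e$ and that $mu_l$ has length $m_l$.

Every list is a retract of a multiple of $e$. So the nonzero element of $R_l$ to which we apply the lemma generates $R_{l+1}$ as an ideal. All the $R_l$ are countable. Hence we can arrange that each of their elements either eventually becomes zero or is treated at some later step. The direct limit $R$ is then simple and regular.

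If $M_j(R)$ is not directly finite, then $R^j\cong R^j\oplus Q$ with $Q\neq0$. By simplicity, $R$ is a summand of a multiple of $Q$, so $R^{j+1}$ is a summand of $R^j$. This implies that $(j+1)u_l\lesssim ju_l$ for some $l$. Theorem \ref{Main} excludes this for $j=m$ in case (I), and for every $j$ in case (II).

In case (I) we also have $R^{m+1}\cong R^{m+2}$, which proves (1). In case (II), let $P$ be the module induced by the original object $f$. The stated isomorphisms come from $\ef_1$. The image of $f$ in $\ef_{m_l}$ is a list of length $m_l$ in which $f$ occurs. By Theorem \ref{Main}, it is not isomorphic to $u_l=m_le$. Hence $P\not\cong R$. \qed
\end{pf}

Part (1) is a counterpart for regular rings of R\o rdam's simple $C^*$-algebra with a finite and an infinite projection \cite{Rordam}.

The ring in (2) has a rank function (Chapter 18 of \cite{Goodearl}). So its finitely generated projective modules have a faithful additive dimension. In contrast with the rings of \cite{Vas}, no such dimension distinguishes $P$ from $R$. The countability of $k$ is necessary in (2), because a regular algebra with a rank function over an uncountable field is unit-regular (\cite{GM}; see Section 4 of \cite{Ara}).

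\subsection{Stable Rank.}

By Theorem 3.2 of \cite{AGOP}, a regular ring $R$ has stable rank at most $n$ if and only if the following holds in $\Proj(R)$, where $u=[R]$. Whenever $nu+p=u+q$, there is $d$ with $nu=u+d$ and $d+p=q$. Fields have stable rank $1$.

\begin{thm}\label{StableRank}
For every $n\geq2$ and every field $k$, there is a regular $k$-algebra of stable rank $n$.
\end{thm}
\begin{pf}
Let
\[M=\langle u,x,x',y\;|\;u=x+x',\;\;(n-1)u+x=u+y\rangle.\]
This presentation is homogeneous for the degrees $2,1,1,2n-3$. No relation applies to the list $y$, so $x\not\leq y$. Put $z=(n-1)u$, and note that $\deg z>\deg y$.

We enlarge each step in the construction of $\ef$. Whenever idempotent matrices $e$ and $e'$ satisfy $z\lesssim\im e$ and $\im e\oplus h\cong\im e'\oplus h$ for some list $h$, we also adjoin an isomorphism $\im e\rightarrow\im e'$. Let $R$ be the endomorphism ring of $u$ in the resulting regular category. In $\Proj(R)$, the equation $nu+p=u+q$ now implies $z+p=q$. So the stable rank is at most $n$. To see that it exceeds $n-1$, it suffices to show that $x\lesssim y$ still fails.

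Suppose that $x\lesssim y$. We repeat the proof of Proposition \ref{Encoding}, interpreting each new isomorphism by a symbol of kind (S1). If $(B,p,p')$ defines $e$, we take $C=\ker(p-p')$ and $\iota=p$, so that $\iota$ identifies $C(V)$ with $\im e$. We choose $C'$ for $e'$ in the same way. Before this symbol, we interpret the finitely many generators that witness the conditions on $e$ and $e'$.

In the theory preceding this symbol we then have
\begin{equation}\label{Large}
z\tle C,\qquad C\tle C',\qquad C'\tle C.
\end{equation}
Indeed, the witnesses give injections $C_1(V)\rightarrow C_2(V)$, where $(C_1,C_2)$ is $(z,C)$, $(C\oplus h,C'\oplus h)$ or $(C'\oplus h,C\oplus h)$. Pullbacks express the graph of each injection by a diagram $B'$ such that, on models, $B'\rightarrow C_1$ is bijective and $B'\rightarrow C_2$ is injective. Lemmas \ref{Chase} and \ref{Split} give $C_1\tle B'\tle C_2$, and we cancel $h$.

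By Proposition \ref{Start} there is a transfer from $x$ to $y$. We remove the symbols from the last one down to the basic ones. Complement symbols are removed by Proposition \ref{Eliminate}.

Consider a new isomorphism symbol whose axioms with targets $C$ and $C'$ occur $\alpha$ and $\beta$ times. Its two loads satisfy $r+r'\leq\alpha+\beta$. On an interval where both loads are constant, apply Lemma \ref{Compress} to each group of slots and delete the vertex. The symbol leaves $(C\oplus C')^{\alpha+\beta}$ in the source. In the target it leaves $C^{\alpha+r}\oplus C'^{\beta+r'}$, together with kernels that are $\tle0$. By (\ref{Large}) and cancellation, we can replace all of these by a single summand $C^{\alpha+\beta-r-r'}$ in the source, at the cost of adding earlier axioms.

If $r+r'=\alpha+\beta$ on all of $[-2,2]$, then both loads are constant, since both are lower semicontinuous. In this case we obtain a transfer for the shorter theory. If this happens for every new symbol, Proposition \ref{Count} gives $x\leq y$, a contradiction.

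Otherwise, $r+r'<\alpha+\beta$ for some symbol at some $\delta$. Replace $I$ by $\{\delta\}$. Since $z\tle C$, we obtain $x\oplus z\tle x\oplus y$ in the shorter theory. Over a single point all loads are constant, so we can continue to remove symbols, discarding surplus summands of the source. When only basic symbols remain, the count leading to (\ref{Room}) gives $w(\delta)\geq z$ coordinatewise. But (\ref{Room}) and $r_j+r'_j\leq\alpha_j+\beta_j$ give $\deg w(\delta)\leq\deg y<\deg z$. This is again a contradiction. \qed
\end{pf}

\subsection{Questions.}

Our results control the order on the image of $M$. They do not compute all of $\Proj(R)$, and they leave the following questions open.
\begin{enumerate}
\item Can $\phi$ in Corollary \ref{Embedding} be chosen injective for every conical monoid $M$?
\item Is every countable conical refinement monoid with an order-unit isomorphic to $\Proj(R)$ for a regular ring $R$? Corollary \ref{NonSeparative} shows that separativity is not an obstruction.
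\end{enumerate}

\end{document}
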